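\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\oo}{\mathcal O}
\newcommand{\ff}{\mathcal F}
\newcommand{\hh}{\mathcal H}
\newcommand{\rr}{\mathcal R}
\newcommand{\hK}{\widehat K}
\newcommand{\hH}{\widehat H}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ind}{ind}
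\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\lcm}{lcm}

\title[Integral Riemann-Roch in Deligne cohomology]{The integral Grothendieck-Riemann-Roch theorem in Deligne cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Riemann-Roch theorem with values in Hodge filtered $K$-theory for coherent sheaves and arbitrary holomorphic maps between compact complex manifolds. We deduce the Grothendieck-Riemann-Roch theorem in integral Deligne cohomology, with the smallest possible multiplier. More generally, we determine all the universal integral relations between the Chern classes of a direct image and the Gysin images of characteristic classes. No projectivity or K\"ahler hypothesis is made.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact complex manifold. A holomorphic vector bundle on $X$ has Chern classes in the integral Deligne cohomology groups $H^{2p}_D(X,\Z(p))$, from which its topological, Bott-Chern and Hodge classes can be recovered (see \cite{EV}). For $p=1$ this group is $\mathrm{Pic}(X)$. If $X$ is K\"ahler, it is an extension of the group of integral Hodge classes by an intermediate jacobian.

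Now let $G(X)$ be the Grothendieck group of coherent sheaves, and let $f:X\to Y$ be a holomorphic map between compact complex manifolds. Put $d=\dim X-\dim Y$ and $T_f=TX-f^*TY$. The Grothendieck-Riemann-Roch (GRR) formula reads
\begin{equation}\label{grr}
\ch(f_!x)=f_*\bigl(\ch(x)\td(T_f)\bigr),\qquad x\in G(X).
\end{equation}
The algebraic proof breaks down at two places: a coherent sheaf may have no locally free resolution \cite{Vo}, and $f$ may not factor through a projective bundle over $Y$. Formula \eqref{grr} was nevertheless proved in Hodge cohomology by O'Brian, Toledo and Tong \cite{OTT} (see \cite{ClS} for a recent approach), and Levy proved its analogue in topological $K$-theory \cite{Le}. In Deligne cohomology, Grivaux obtained the following result.

\medskip
\noindent\textbf{Theorem} \cite{Gr}. \textit{Coherent sheaves have Chern classes in $H_D^{2p}(X,\Q(p))$ which extend those of vector bundles, commute with pullbacks and satisfy the Whitney formula. Formula \eqref{grr} holds for these classes when $f$ is projective.}
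\medskip

Integral coefficients and non projective maps are both left open in \cite{Gr}, and also in Wu's extension to rational Bott-Chern cohomology \cite{Wu}. With real coefficients, $H^{2p}_D(X,\R(p))$ is the real Bott-Chern group of bidegree $(p,p)$ (see \cite{Bur}). There, Bismut, Shen and Wei removed the projectivity assumption by means of hypoelliptic operators.

\medskip
\noindent\textbf{Theorem} \cite{BSW}. \textit{Formula \eqref{grr} holds in real Bott-Chern cohomology for every $f$.}
\medskip

None of these results detects the torsion points of the intermediate jacobians. For algebraic varieties, torsion was taken into account by Pappas (see \cite{Mad} for a topological counterpart for surface bundles). Let
\[
T_m=\prod_{\ell\ \mathrm{prime}}\ell^{\lfloor m/(\ell-1)\rfloor}
\]
be the denominator of the Todd polynomial of degree $m$ \cite[Lemma 1.7.3]{Hi}, and put $T_m=1$ for $m<0$. The polynomials $s_p=p!\ch_p$ and $T_m[\ch\cdot\td]_m$ have integer coefficients \cite[\S\,2]{Pa}.

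\medskip
\noindent\textbf{Theorem} \cite{Pa}. \textit{For a projective morphism of smooth quasi-projective varieties in characteristic zero, the codimension $p$ part of the GRR formula holds in the Chow group after multiplication by $T_{p+d}$ if $d\geq0$, and by $T_p$ if $d<0$.}
\medskip

Our main result is integral and applies to all holomorphic maps. It involves the Hodge filtered $K$-theory ring $K_D(X)$, which is Karoubi's multiplicative $K$-theory for the Hodge filtration \cite{Ka2}. This ring has Gysin morphisms, and its elements have Chern classes in integral Deligne cohomology (Section \ref{sec:K}).

\begin{theorem}\label{main}
For every compact complex manifold $X$ there is a ring morphism $\tau:G(X)\to K_D(X)$, compatible with pullbacks, with the following properties. We write $c_p(x)=c_p(\tau(x))\in H^{2p}_D(X,\Z(p))$.
\begin{enumerate}
\item[(i)] The classes $c_p$ satisfy the Whitney formula and are the usual ones for locally free sheaves. Their images in rational Deligne cohomology are the classes of \cite{Gr}.
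\item[(ii)] For every holomorphic map $f:X\to Y$ between compact complex manifolds and every $x\in G(X)$,
\[
\tau(f_!x)=f_*\tau(x)\qquad\text{in }K_D(Y).
\]
\item[(iii)] For the same $f$ and $x$, let $p\geq1$ and $\mu=\lcm(p!,T_{p+d})$. Then
\[
\frac{\mu}{p!}\,s_p(f_!x)=f_*\Bigl(\mu\,\bigl[\ch(x)\td(T_f)\bigr]_{p+d}\Bigr)\qquad\text{in }H_D^{2p}(Y,\Z(p)),
\]
where the argument of $f_*$ is read as a polynomial with integer coefficients in the Chern classes.
\end{enumerate}
\end{theorem}

For $d\geq0$ the integer $\mu$ is the multiplier of Pappas. For $d<0$ it divides his multiplier, and is smaller in general.

Formula (iii) is one relation among many, and we can describe them all. Fix integers $d$ and $r$. Let $\Lambda=\Z[c_1,c_2,\dots;t_1,t_2,\dots]$, with $\deg c_i=\deg t_i=i$. We write the series $\ch$, with constant term $r$, in the variables $c_i$, and the series $\td$ in the variables $t_i$. To each monomial $Q\in\Lambda$ of degree at least $d$ we attach a variable $k_Q$ of degree $\deg Q-d$. We put $k_Q=0$ for the other monomials and extend $Q\mapsto k_Q$ linearly. Let
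\[
\mathcal P=\Z[\gamma_0,\gamma_1,\dots;(k_Q)_Q],\qquad \deg\gamma_p=p.
\]
If $f$ has relative dimension $d$ and $x$ has rank $r$, an element $\Phi$ of $\mathcal P$ gives a class $\Phi(f,x)$ in $\bigoplus_pH^{2p}_D(Y,\Z(p))$ by the substitutions
\[
\gamma_0\mapsto\operatorname{rank}f_!x,\qquad \gamma_p\mapsto c_p(f_!x),\qquad k_Q\mapsto f_*\,Q\bigl(c(x),c(T_f)\bigr).
\]
Formula \eqref{grr} is encoded by the ring morphism $\rho:\mathcal P\to\Q[(k_Q)_Q]$ which fixes the $k_Q$ and satisfies
\[
\rho(\gamma_0)=k_{[\ch\cdot\td]_d},\qquad \rho\bigl(s_p(\gamma_1,\dots,\gamma_p)\bigr)=p!\,k_{[\ch\cdot\td]_{p+d}}.
\]

\begin{theorem}\label{relations}
For $\Phi\in\mathcal P$, the following conditions are equivalent:
\begin{enumerate}
\item[(a)] $\rho(\Phi)=0$;
\item[(b)] $\Phi(f,x)=0$ in integral Deligne cohomology for every holomorphic map $f:X\to Y$ of relative dimension $d$ between compact complex manifolds and every $x\in G(X)$ of rank $r$.
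\end{enumerate}
\end{theorem}

Thus every formal consequence of \eqref{grr} which can be written with integer coefficients is true integrally. The theorem also shows that $\mu$ is optimal (Remark \ref{optimal}).

\medskip
Let us describe the proof and its sources. We define $\tau$ with Block's cohesive modules \cite{Bl}, as is done in \cite{BSW} for the Bott-Chern character. The Gysin morphisms are built from the description of differential $K$-theory by characters (see \cite{BM}, \cite{SS}) and from a smoothing of currents used for cobordism in \cite{BSSW} and \cite{HQ}. Immersions are handled by deformation to the normal cone \cite{BFM}.

The main case is that of a projection $X\times Y\to Y$. If $X$ is not K\"ahler, the local index theorem fails in general for $\db+\db^*$ (see \cite{Bi}). However, Deligne cohomology only involves the Hodge filtration, so that $\db^*$ may be replaced by any operator of degree $-1$ with the same symbol. For a suitable choice, which is not the adjoint of $\db$, Getzler's rescaling \cite{Ge} works for every hermitian metric. This is related to Bismut's theorem on Dirac operators with closed torsion form \cite{Bi}. We get an analytic direct image in differential $K$-theory, in the spirit of \cite{BS} and \cite{FL}. By duality it differs from the Gysin morphism by a factor $u\in K_D(X)$. We then find $u=1$ by testing on the diagonal, a device known in Hochschild homology (see \cite{Mar}, \cite{Gr2}). Only elliptic operators are used. Finally, Theorem \ref{relations} follows from Theorem \ref{main} (ii) and from Wilson's theorem on the spaces of the spectrum $MU$ \cite{Wi}.

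We keep throughout to the setting of \cite{Gr}: non compact manifolds and singular spaces are not treated.

\medskip
Section \ref{sec:K} introduces $K_D$ and its Gysin morphisms, and Section \ref{sec:tau} constructs $\tau$. Theorem \ref{main} (ii) is proved for immersions in Section \ref{sec:imm} and in general in Section \ref{sec:proj}. Section \ref{sec:int} contains the proofs of Theorem \ref{relations} and of the rest of Theorem \ref{main}. The Appendix constructs the index class used in Section \ref{sec:proj}.

\section{Notations and conventions}

Complex manifolds are compact. Smooth manifolds are closed, except for cylinders and bordisms. All of them have pure dimension, but may be disconnected. Forms and currents have complex coefficients, and connections need not be unitary.

\medskip
\textit{Coherent sheaves}
\medskip

The group $G(X)$ is also the Grothendieck group of $D^b_{\mathrm{coh}}(X)$. Its product, the pullback $f^!$ and the direct image $f_!$ are induced by the derived functors.

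\medskip
\textit{Weights}
\medskip

A form or current of type $(p,q)$ has \emph{weight} $q-p$, and $W_k$ denotes the span of those of weight at most $k$. Thus $W_0$ is $F^p$ in degree $2p$, and $W_{-1}$ is $F^p$ in degree $2p-1$. Weights are preserved by holomorphic pullbacks and direct images. If $E$ is a $\Z$-graded bundle, a $(p,q)$-form with values in the endomorphisms of $E$ of degree $j$ has weight $q-p+j$. Weights add under products. The supertrace vanishes for $j\neq0$, so it sends elements of weight at most $k$ to $W_k$.

\medskip
\textit{Superconnections}
\medskip

We follow the sign rules of \cite{BGV}; brackets are supercommutators. For a superconnection $A$, the form $\ch(A)$ is $\str e^{-A^2}$, with its component of degree $2p$ divided by $(2i\pi)^p$. For a path $(A_s)$, the form $\CS(A_s)$ is $-\int\str(\dot A_se^{-A_s^2})\,ds$, with its component of degree $2p-1$ divided by $(2i\pi)^p$. Its differential is the variation of $\ch(A_s)$. We write $\CS(A_0,A_1)$ when the path is a segment.

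Let $A_{[k]}$ be the component of $A$ of form degree $k$. If $A_{[0]}$ is self-adjoint and invertible, we put
\[
A^{(s)}=\sum_k s^{(1-k)/2}A_{[k]},\qquad \eta(A)=-\CS\bigl((A^{(s)})_{s\geq1}\bigr).
\]
The operator $\exp(-(A^{(s)})^2)$ decays exponentially as $s\to\infty$, and $d\eta(A)=\ch(A)$.

\medskip
\textit{Orientations}
\medskip

An \emph{orientation} of a smooth map $f:M\to B$ will mean a pair $T^\pm$ of complex bundles with connection on $M$, together with a stable real isomorphism $TM\oplus T^-\simeq f^*TB\oplus T^+$. Adding the same bundle with connection to $T^+$ and $T^-$ does not change the orientation. We put $T_f=T^+-T^-$ and denote its Todd form by $\Td(f)$. Orientations can be composed, and pulled back by transverse maps. An \emph{oriented manifold} $M$ is one whose map to a point is oriented, and we then write $\Td(M)$.

\medskip
\textit{Currents}
\medskip

For $f:M\to B$, let $N_f^*$ be the set of nonzero covectors $\xi$ at points $f(m)$ such that $\xi\circ df_m=0$. The direct image of a smooth form has its wave front set in $N^*_f$. A current on $B$ is \emph{admissible} if its wave front set lies in a finite union of sets $N^*_{f_i}$. It can then be pulled back by any map transverse to the $f_i$, and these pullbacks satisfy the Stokes and base change formulae (see \cite[\S\,8.2]{Ho}). Admissible currents are stable under such pullbacks, under direct images and under pseudodifferential operators. A map to $B$ is \emph{generic} if it is transverse to the finitely many maps $f$, $f_i$ under consideration.

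\section{Deligne cohomology and Hodge filtered $K$-theory}\label{sec:K}

\subsection{Differential $K$-theory}
Let $M$ be a smooth manifold. The group $\hK(M)$ is generated by classes $[E,\nabla]$ of bundles with connection and by classes $a(\theta)$, where $\theta$ is an odd form modulo exact forms. The relations say that both symbols are additive and that $[E,\nabla_1]-[E,\nabla_0]=a(\CS(\nabla_0,\nabla_1))$ (see \cite[\S\,2]{FL}). It is a commutative ring, whose quotient by the image of $a$ is the topological $K$-theory $K(M)$. The \emph{curvature} $R$ is the ring morphism given by $R[E,\nabla]=\ch(\nabla)$ and $Ra(\theta)=d\theta$. We have $a(\theta)x=a(\theta R(x))$. For $x\in\hK([0,1]\times M)$ we have the homotopy formula
\begin{equation}\label{homotopy}
x_{|1}-x_{|0}=a\Bigl(\int_{[0,1]}R(x)\Bigr).
\end{equation}
A class is \emph{flat} if its curvature vanishes. By \eqref{homotopy}, flat classes are invariant under deformation.

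A superconnection $A$ on $E=E^+\oplus E^-$ defines the class
\[
[E,A]=[E^+,\nabla]-[E^-,\nabla]+a(\CS(\nabla,A)),
\]
where $\nabla$ is any even connection. It has curvature $\ch(A)$ and is multiplicative under tensor products. If $A_{[0]}$ is self-adjoint and invertible, then
\begin{equation}\label{eta}
[E,A]=a(\eta(A)).
\end{equation}
Indeed the difference is flat, so we may deform $A$ to $\nabla+v$ with $v^2=1$ and $[\nabla,v]=0$. Both sides are then zero.

Let $\Sigma$ be an oriented manifold of odd dimension and let $y\in\hK(\Sigma)$. Products of copies of $BU$ have no odd complex bordism, so $\Sigma$ bounds an oriented manifold $U$ to which $y$ extends. We put
\begin{equation}\label{oint}
\oint_\Sigma y=\int_UR(y)\Td(U)\quad\in\C/\Z .
\end{equation}
This is independent of the choices, by the integrality theorem \cite{AH} applied to the union of two such manifolds. We have $\oint_\Sigma a(\theta)=\int_\Sigma\theta\Td(\Sigma)$. If $P$ is oriented of even dimension and $y'\in\hK(P)$, then
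\begin{equation}\label{product}
\oint_{\Sigma\times P}y\times y'=\Bigl(\int_PR(y')\Td(P)\Bigr)\oint_\Sigma y .
\end{equation}
A smooth map $\sigma:\Sigma\to M$ is called a \emph{test cycle}. We will use the following standard description of flat classes. In \cite{Lo} the number \eqref{oint} is written as a reduced eta invariant, which is the same by the Atiyah-Patodi-Singer theorem.

\begin{proposition}[see \cite{CF}, {\cite[Ch.\ 7]{Ka1}}, \cite{Lo}]\label{flat}
The flat classes form the $K(M)$-module $K^{-1}(M,\C/\Z)$. We have $K_1(M)=MU_{\mathrm{odd}}(M)\otimes_{MU_*}\Z$, where $MU_*$ acts on $\Z$ by the Todd genus, and the pairing $\oint_\Sigma\sigma^*x$ gives the universal coefficient isomorphism
\[
K^{-1}(M,\C/\Z)\simeq\Hom(K_1(M),\C/\Z).
\]
\end{proposition}

In particular a class in $\hK(M)$ is determined by its curvature and its values on generic test cycles.

\subsection{The ring $K_D(X)$ and its Chern classes}\label{chern}

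\begin{definition}
If $X$ is a complex manifold, we put
\[
K_D(X)=\{x\in\hK(X)\ ;\ R(x)\in W_0\}\big/a(W_{-1}).
\]
\end{definition}

This is a ring, contravariant for holomorphic maps. Deligne cohomology has a similar description. Let $\hH^{2p}(M)$ be the group of differential characters on $(2p-1)$-cycles with values in $\C/\Z$ \cite{CS}. It also has maps $R$ and $a$ and a homotopy formula, and its flat part is $H^{2p-1}(M,\C/\Z)$. Writing the Deligne complex as a cone, one gets
\begin{equation}\label{deligne}
H^{2p}_D(X,\Z(p))=\{\chi\in\hH^{2p}(X)\ ;\ R(\chi)\in W_0\}\big/a(W_{-1}),
\end{equation}
compatibly with products and pullbacks (see \cite{EV}, \cite{HL}).

By \cite{Bu} there are natural maps $\hat c_p:\hK(M)\to\hH^{2p}(M)$ which extend the Cheeger-Simons classes and satisfy the Whitney formula. The curvature of $\hat c_p(x)$ is obtained from $R(x)$ by Newton's formulae. The homotopy formula, applied to $x+a(s\theta)$, gives
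\begin{equation}\label{variation}
\hat c_p(x+a(\theta))=\hat c_p(x)+a(\theta'),
\end{equation}
where $\theta'$ is a universal sum of products of one component of $\theta$ by components of $R(x)$ and $d\theta$. In \cite{Bu} forms are real. Formula \eqref{variation} with $\theta$ imaginary defines the extension to complex forms, and the stated properties persist because flat classes are invariant under deformation.

If $R(x)\in W_0$ and $\theta\in W_{-1}$, then $\theta'\in W_{-1}$. We thus obtain natural maps
\[
c_p:K_D(X)\longrightarrow H_D^{2p}(X,\Z(p))
\]
which satisfy the Whitney formula.

\subsection{Gysin morphisms for smooth maps}
Let $f:M\to B$ be an oriented map of even relative dimension.

\begin{proposition}\label{smoothgysin}
Let $x\in\hK(M)$, and let $\theta$ be an admissible odd current on $B$ such that $\omega=f_*(R(x)\Td(f))-d\theta$ is smooth. There is a unique class $f_*^\theta x\in\hK(B)$ of curvature $\omega$ such that
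\begin{equation}\label{defgysin}
\oint_\Sigma\sigma^*(f^\theta_*x)\,y=\oint_{\Sigma\times_BM}x\,y-\int_\Sigma\sigma^*\theta\;R(y)\Td(\Sigma)
\end{equation}
for all generic test cycles $\sigma:\Sigma\to B$ and all $y\in\hK(\Sigma)$. It is additive in $(x,\theta)$ and has the following properties.
\begin{enumerate}
\item[(i)] If $\beta$ is smooth and $\zeta$ is admissible, then $f_*^{\theta+\beta+d\zeta}x=f_*^\theta x-a(\beta)$.
\item[(ii)] If $\theta=f_*(\beta\Td(f))$, then $f_*^\theta a(\beta)=0$.
\item[(iii)] For $z\in\hK(B)$, we have $f_*^{\theta R(z)}(x\,f^*z)=(f_*^\theta x)\,z$.
\item[(iv)] We have $g_*^{\theta'}f_*^\theta x=(gf)_*^{\theta''}x$, where $\theta''=\theta'+g_*(\theta\Td(g))$.
\item[(v)] The construction commutes with base change by generic maps $B'\to B$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the differentiable Riemann-Roch theorem \cite{AH}, the class of $\omega$ is the Chern character of an element of $K(B)$. Hence there is $x'\in\hK(B)$ with $R(x')=\omega$. Let $\lambda(\Sigma,\sigma,y)$ be the right-hand side of \eqref{defgysin} minus $\oint_\Sigma\sigma^*x'\,y$. If $(\Sigma,\sigma,y)$ bounds a manifold $U$, whose map to $B$ we may take generic, then
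\[
\oint_{\Sigma\times_BM}x\,y=\int_{U\times_BM}R(x)R(y)\Td(f)\Td(U)=\int_U(\omega+d\theta)R(y)\Td(U),
\]
and $\lambda(\Sigma,\sigma,y)=0$ by the Stokes formula. Two lifts of an element of $K(\Sigma)$ are joined on a cylinder, and so are two orientations with the same stable complex structure. Therefore $\lambda$ is a morphism
\[
MU_{\mathrm{odd}}(B\times\Z\times BU)\longrightarrow\C/\Z .
\]
The $MU_*$-module $MU_*(\Z\times BU)$ is free on even generators, so the source is generated by products $(\Sigma,\sigma,1)\times(P,y')$. By \eqref{product}, $\lambda$ is determined by its values for $y=1$, and these define a morphism $K_1(B)\to\C/\Z$. Adding the corresponding flat class to $x'$, we get $\lambda=0$. This proves existence. Uniqueness follows from Proposition \ref{flat}.

In each of (i)--(v), the two sides have the same curvature, and by \eqref{defgysin} the same values on generic test cycles. For (iii) we use $y=\sigma^*z$, and for (iv) we apply \eqref{defgysin} twice.
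\end{proof}

For a differential character $\chi$ on $M$, and $\theta$ admissible with $f_*R(\chi)-d\theta$ smooth, we define in the same way a character of curvature $f_*R(\chi)-d\theta$ by
\[
(f_*^\theta\chi)(c)=\chi(c\times_BM)-\int_c\theta ,
\]
where $c$ is a generic smooth singular cycle. Properties (i) and (v) hold again. If $f$ is holomorphic, $R(\chi)\in W_0$ and $\theta\in W_{-1}$, this character represents the usual Gysin image in \eqref{deligne}. Indeed the latter is defined by pushing forward currents in the cone complex \cite{EZ}, and $\theta$ modifies the resulting cocycle by a coboundary.

The currents $\theta$ are provided by the next lemma.

\begin{lemma}\label{J}
There is a pseudodifferential operator $J$ on the forms of $B$, lowering the degree by one, such that $1-dJ-Jd$ is smoothing. If $B$ is complex, we can choose $J$ such that $J(W_k)\subset W_{k-1}$.
\end{lemma}

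\begin{proof}
Let $\delta=d^*$ in the first case and $\delta=\db^*$ in the second. The operator $L=d\delta+\delta d$ commutes with $d$. Its principal symbol is scalar and positive, since $[\partial,\db^*]$ has order one. Put $J=\delta\int_0^1e^{-sL}ds$. The integral is a parametrix of $L$, and $dJ+Jd=1-e^{-L}$. In the complex case $L$ preserves each $W_k$, and $\delta$ lowers the weight by one.
\end{proof}

We may therefore take $\theta=Jf_*(R(x)\Td(f))$, whose wave front set lies in $N_f^*$. If $\theta$ and $\theta'$ are two possible choices, then $d(\theta'-\theta)$ is smooth, so that
\begin{equation}\label{twochoices}
\theta'-\theta=\beta+dJ(\theta'-\theta)\qquad\text{with $\beta$ smooth.}
\end{equation}

\subsection{Gysin morphisms for holomorphic maps}
We orient a holomorphic map $f:X\to Y$ by $T^+=TX$ and $T^-=f^*TY$, with connections compatible with the holomorphic structures. Then $\Td(f)\in W_0$. If $R(x)\in W_0$, Lemma \ref{J} allows us to choose $\theta$ in $W_{-1}$.

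\begin{proposition}\label{gysin}
The classes $f^\theta_*x$ with $\theta\in W_{-1}$ define a morphism $f_*:K_D(X)\to K_D(Y)$ which depends only on $f$. Moreover:
\begin{enumerate}
\item[(i)] $(gf)_*=g_*f_*$, $\mathrm{id}_*=\mathrm{id}$ and $f_*(x\,f^*z)=(f_*x)\,z$.
\item[(ii)] $f_*$ commutes with base change by holomorphic maps transverse to $f$.
\item[(iii)] If $i:D\to X$ is a smooth hypersurface, then $i_*1=1-[\oo(-D)]$, the line bundle being endowed with any compatible connection.
\item[(iv)] If $f$ is a projective bundle, then $f^*$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\theta,\theta'\in W_{-1}$, the form $\beta$ in \eqref{twochoices} lies in $W_{-1}$. By Proposition \ref{smoothgysin} (i) and (ii), the class of $f_*^\theta x$ in $K_D(Y)$ depends neither on $\theta$ nor on the representative $x$.

Next we deform the orientation, and let $\beta$ be the transgression of $\Td(f)$. By \eqref{oint} applied to a cylinder, $f_*^\theta x$ is unchanged provided that $f_*(R(x)\beta)$ is added to $\theta$. So $f_*$ is unchanged if $\beta\in W_{-1}$. This applies to a change of compatible connections. It also allows us to replace the middle term of an exact sequence of holomorphic bundles by the sum of the two others: we use triangular connections, for which $\beta=0$.

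Now (i) follows from Proposition \ref{smoothgysin} (iii) and (iv). Point (ii) follows from Proposition \ref{smoothgysin} (v) and the exact sequence $0\to TX'\to TX\oplus TY'\to TY\to0$ on $X'=X\times_YY'$.

(iii) Let $s$ be the canonical section of $L=\oo(D)$. We may orient $i$ by $-L_{|D}$. The current $\theta_0=\nabla s/(2i\pi s)$ is admissible, has type $(1,0)$ and satisfies $d\theta_0=\delta_D-c_1(L,\nabla)$. For $\theta=\theta_0\Td(L)^{-1}$, the curvature of $i_*^\theta1$ is
\[
c_1(L,\nabla)\Td(L)^{-1}=1-\ch(L^{-1},\nabla).
\]
Let $\sigma:\Sigma\to X$ be a generic test cycle. Choose $U$ with boundary $\Sigma$ to which $\sigma^*(L,\nabla)$ extends, and extend $\sigma^*s$ to a section transverse to zero. Its zero set $D_U$, oriented by $TU-L$, has boundary $\Sigma\times_XD$. The equation for $d\theta_0$ still holds on $U$. Hence
\[
\oint_\Sigma\sigma^*i_*^\theta1=\int_U(\delta_{D_U}-d\theta_0)\Td(L)^{-1}\Td(U)=\oint_\Sigma\sigma^*(1-[L^{-1},\nabla]).
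\]

(iv) A class $z$ of rank zero is nilpotent, because a power of $z$ is of the form $a(\beta)$, and $a(\beta)z^k=a(\beta R(z)^k)$. A projective space has Todd genus one, so $f_*1$ has rank one and is invertible. We conclude by the formula $f_*f^*z=(f_*1)z$.
\end{proof}

\section{Construction of the classes}\label{sec:tau}

A \emph{cohesive module} on $X$ is a smooth $\Z$-graded bundle $E$ of finite rank, with an operator $A''$ of total degree one on $\mathcal A^{0,*}(X,E)$ which satisfies the Leibniz rule for $\db$ and has square zero. The morphisms from $E'$ to $E$ form the complex $\mathcal A^{0,*}(X,\Hom(E',E))$.

\begin{theorem}[\cite{Bl}, {\cite[\S\,5 and 6]{BSW}}]\label{block}
The functor which sends $E$ to the complex of sheaves $(\mathcal A^{0,*}(E),A'')$ is a triangulated equivalence from the homotopy category of cohesive modules to $D^b_{\mathrm{coh}}(X)$. It takes pullbacks and tensor products to the derived ones.
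\end{theorem}

The operator $A''$ has weight one. We denote its component of form degree zero by $v$. A superconnection $A$ on $E$ is \emph{adapted} if $A-A''$ has weight at most $-1$. An example is $A''+\nabla'$, where $\nabla'$ is the $(1,0)$ part of a connection which preserves the grading.

\begin{lemma}\label{weights}
Let $A$ be an adapted superconnection on $E$.
\begin{enumerate}
\item[(i)] We have $\ch(A)\in W_0$. If $(A_s)$ is a path of adapted superconnections, then $\CS(A_s)\in W_{-1}$.
\item[(ii)] If $A_{[0]}=v+v^*$ and this operator is invertible, then $\eta(A)$ lies in $W_{-1}$ modulo exact forms.
\item[(iii)] Let $\phi:E'\to E$ be a closed morphism of degree zero, and let $A_0$ be a direct sum of adapted superconnections on $E'[1]\oplus E$. Then $A_0+\phi$ is adapted to the cone of $\phi$, and $\CS(A_0,A_0+\phi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $(A'')^2=0$, the curvature $A^2$ has weight at most zero. Besides, $\dot A_s$ has weight at most $-1$.

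(ii) Let $\nu$ be the grading operator of $E$. The component $A''_{[k]}$ has degree $1-k$ on $E$. Hence $A^{(s)}=s^{\nu/2}\widetilde A_ss^{-\nu/2}$, where $\widetilde A_s$ is adapted, and
\[
\str\bigl(\dot A^{(s)}e^{-(A^{(s)})^2}\bigr)=\str\Bigl(\frac{d\widetilde A_s}{ds}\,e^{-\widetilde A_s^2}\Bigr)-\frac1{2s}\,d\str\bigl(\nu e^{-(A^{(s)})^2}\bigr).
\]
The first term on the right lies in $W_{-1}$, and the three supertraces decay exponentially.

(iii) The curvature of $A_0+s\phi$ is triangular and $\phi$ is strictly triangular.
\end{proof}

\begin{proposition}\label{tau}
The formula $\tau(E)=[E,A]$, with $A$ adapted, defines a ring morphism $\tau:G(X)\to K_D(X)$ which commutes with pullbacks.
\end{proposition}

\begin{proof}
By Lemma \ref{weights} (i), $[E,A]$ defines an element of $K_D(X)$ which is independent of $A$. By (iii), the cone of $\phi:E'\to E$ has class $\tau(E)-\tau(E')$. If $E$ is contractible, the complex $(E,v)$ is exact at each point, so $v+v^*$ is invertible. Taking $A=A''+\nabla'+v^*$, we get $\tau(E)=0$ by \eqref{eta} and (ii). Thus $\tau$ is invariant under homotopy equivalences and additive on triangles. Pullbacks and tensor products of adapted superconnections are adapted. The result now follows from Theorem \ref{block}.
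\end{proof}

By \S\,\ref{chern}, the classes $c_p(x)=c_p(\tau(x))$ commute with pullbacks and satisfy the Whitney formula. For a line bundle, $c_1$ is its class in $\mathrm{Pic}(X)$ and the higher classes vanish. By the splitting principle we recover the usual classes for all locally free sheaves.

\section{The Riemann-Roch theorem for immersions}\label{sec:imm}

\begin{theorem}\label{immersion}
If $i:Z\to X$ is a closed immersion of complex manifolds and $x\in G(Z)$, then $\tau(i_!x)=i_*\tau(x)$.
\end{theorem}

\begin{proof}
Put $\delta(i,x)=\tau(i_!x)-i_*\tau(x)$. By Propositions \ref{gysin} (ii) and \ref{tau}, this class commutes with transverse base change.

Suppose first that $i$ is the section $\PP(\oo)$ of a bundle of lines $\pi:\PP(N\oplus\oo)\to Z$. Since $x=i^!\pi^!x$, the projection formulae reduce us to $x=1$. By Proposition \ref{gysin} (iv) we may pass to the flag bundle of $N$, and so assume that $N$ has a complete flag $(N_k)$. Then $\PP(N_{k-1}\oplus\oo)$ is a hypersurface of $\PP(N_k\oplus\oo)$, whose line bundle is the restriction of $L_k=\oo(1)\otimes\pi^*(N_k/N_{k-1})$. By Proposition \ref{gysin} (i) and (iii), $i_*1=\prod_k(1-[L_k^{-1}])$. The same formula gives $i_!1$, so that $\delta(i,1)=0$.

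In general, let $M$ be the blowup of $X\times\PP^1$ along $Z\times\{\infty\}$. Let $\pi:M\to X$ be the projection and $j:Z\times\PP^1\to M$ the natural immersion, and put $\delta=\delta(j,\mathrm{pr}_1^!x)$. The fiber of $M$ over $0$ is $X_0\simeq X$. The fiber over $\infty$ is the sum of $P=\PP(N_{Z/X}\oplus\oo)$ and of the blowup $\widetilde X$ of $X$ along $Z$. The map $j$ is transverse to $X_0$ and $P$, and does not meet $\widetilde X$. Hence
\[
\delta_{|X_0}=\delta(i,x),\qquad \delta_{|P}=0,\qquad\delta_{|\widetilde X}=0,
\]
the second equality being the case already treated. Since $\oo(X_0)\simeq\oo(P+\widetilde X)$, we have
\[
1-[\oo(-X_0)]=\bigl(1-[\oo(-P)]\bigr)+[\oo(-P)]\bigl(1-[\oo(-\widetilde X)]\bigr).
\]
We multiply by $\delta$ and use Proposition \ref{gysin} (i) and (iii). This gives $i_{X_0*}\delta(i,x)=0$. Applying $\pi_*$, we get $\delta(i,x)=0$.
\end{proof}

\section{The Riemann-Roch theorem for projections}\label{sec:proj}

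In this section $X$ is a complex manifold of dimension $n$, with an arbitrary hermitian metric $g$, and $B$ is a smooth manifold. The projections of $X\times B$ on $X$ and $B$ are denoted by $p$ and $q$.

\subsection{A local index theorem}
Let $S=\Lambda^{0,*}T^*X$. In holomorphic coordinates we trivialize $S$ by the forms $d\bar z^J$. The indices $a,b$ run through $1,\dots,n,\bar1,\dots,\bar n$, and repeated indices are summed. We write $\iota_a$ for the contraction with $\partial_a$. For $t>0$ we define endomorphisms of $S$ by
\[
e^{\bar j}=d\bar z^j\wedge,\qquad e^j=-t\,g^{j\bar k}\iota_{\bar k}.
\]
Then $[e^j,e^{\bar k}]=-tg^{j\bar k}$ and $[e^j,e^k]=[e^{\bar j},e^{\bar k}]=0$. We put
\[
c_t(dz^I\wedge d\bar z^J)=e^Ie^{\bar J},\qquad D_t=e^a\partial_a=\db+e^j\partial_j .
\]
These definitions do not depend on the coordinates, because the transition functions of $S$ are antiholomorphic. The operator $e^j\partial_j$ has the same symbol as $t\db^*$, but differs from it in general.

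Let $A$ be a superconnection on a $\Z/2$-graded bundle $E$ over $X\times B$. We regard $\hh=\mathcal A^{0,*}(X,E)$ as a bundle of infinite rank on $B$. If $A=d+\alpha$ in a local frame of $E$, the formula
\[
\A_t=D_t+d_B+c_t(\alpha),
\]
where $c_t$ acts only on the differentials along $X$, is independent of the frame. It defines a superconnection on $\hh$ of the kind considered in the Appendix.

\begin{proposition}\label{local}
As $t\to0$, the forms $\ch(\A_t)$ and $\str(\dot\A_te^{-\A_t^2})$ have asymptotic expansions in integral powers of $t^{1/2}$, in the $C^\infty$ topology. There is a closed even form $\Theta\in W_0$ on $X$, depending only on $g$, such that for all $B$, $E$ and $A$,
\[
\lim_{t\to0}\ch(\A_t)=\int_X\ch(A)\,\Theta .
\]
\end{proposition}

\begin{proof}
\textit{Step 1: the Clifford filtration.} Put $h=t^{1/2}$, and conjugate all operators by the operator equal to $h^k$ on $\Lambda^{0,k}$. Then $e^a$ becomes $h$ times an endomorphism independent of $h$. Let $C_k\subset\End S$ be spanned by the products of at most $k$ of these endomorphisms, and let
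\[
\rr=\bigoplus_{k\geq0}h^kC_k\subset(\End S)[h].
\]
We have $[\rr,\rr]\subset h^2\rr$, and $c_t$ induces an isomorphism of algebras $\Lambda T^*_\C X\simeq\rr/h\rr$. We keep the notation $\rr$ after tensoring with $\Lambda T^*B\otimes\End E$. The supertrace of $S$ vanishes on $C_{2n-1}$, and induces a constant multiple of the Berezin integral on $C_{2n}/C_{2n-1}$ \cite[Ch.\ 3]{BGV}.

\smallskip
\textit{Step 2: the curvature.} We work in a chart. Since the $e^{\bar j}$ are constant,
\[
D_t^2=-h^2g^{j\bar k}\partial_{\bar k}\partial_j+w^j\partial_j,\qquad w^j=e^a(\partial_ae^j)\in h^2C_2 .
\]
The essential point is that there is no first order term in $\partial_{\bar j}$. Define a connection on $S$ over the chart by
\[
\nabla_j=\partial_j,\qquad\nabla_{\bar k}=\partial_{\bar k}+\Gamma_{\bar k},\qquad\Gamma_{\bar k}=-h^{-2}g_{j\bar k}w^j .
\]
The $\Gamma_{\bar k}$ are independent of $h$, are even elements of $C_2$, and do not raise the degree in $S$. We have exactly $D_t^2=-h^2g^{j\bar k}\nabla_{\bar k}\nabla_j$. Next,
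\[
[D_t,c_t(\alpha)]=e^a\partial_a\bigl(c_t(\alpha)\bigr)-[e^{\bar k},c_t(\alpha)]\Gamma_{\bar k}+[e^a,c_t(\alpha)]\nabla_a .
\]
As $\partial_ae^j$ is a combination of $e^1,\dots,e^n$, the first term equals $e^ac_t(\partial_a\alpha)+w^jc_t(\iota_j\alpha)$. As $[e^{\bar k},c_t(\alpha)]=-h^2g^{j\bar k}c_t(\iota_j\alpha)$, the second term, with its sign, equals $-c_t(\iota_j\alpha)w^j$. The sum of these two terms is therefore $c_t(d_X\alpha)$ modulo $h\rr$. In the third term, $[e^a,c_t(\alpha)]$ lies in $h^2\rr$. Adding $c_t(d_B\alpha)+c_t(\alpha)^2$, we obtain
\begin{equation}\label{lich}
\A_t^2=-g^{j\bar k}(h\nabla_{\bar k})(h\nabla_j)+c_t(A^2)+h\bigl(r+r^a\,h\nabla_a\bigr),
\end{equation}
where $r$ and the $r^a$ are smooth sections of $\rr$.

\smallskip
\textit{Step 3: the limit.} Both $\A_t^2$ and $t\dot\A_t$ are polynomials in $h$ and the $h\partial_a$, with smooth coefficients, and the second order part of $\A_t^2$ is scalar and positive. We use the usual semiclassical expansion of the heat kernel. Fix a point of $X$, taken as the origin of coordinates with $g_{j\bar k}(0)=\delta_{jk}$. Put $z=hy$, expand $\A_t^2$ in powers of $h$, and solve the heat equation by Duhamel's series around the term of order zero, which has constant coefficients. The terms of this series are gaussians times polynomials. Truncating the series and cutting it off gives a heat parametrix whose error is of arbitrarily high order in $h$. By G\aa rding's inequality, the operators $e^{-s\A_t^2}$, $0\leq s\leq1$, are uniformly bounded on the Sobolev spaces defined with the $h\partial_a$. It follows that the kernel of $e^{-\A_t^2}$ on the diagonal has an expansion $h^{-2n}\sum_kh^k\kappa_k$, where $\sum_k h^k\kappa_k$ is the value of Duhamel's series at the origin and at time one. The expansion is uniform on $X\times B$ and can be differentiated. The same argument applies after composing with $t\dot\A_t$. This proves the first assertion.

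To compute the series, we trivialize $S$ by parallel transport for $\nabla$ along the rays. The even part of $C_2$ is a Lie algebra whose adjoint action preserves each $C_k$. So this change of frame preserves $\rr$, and the new connection form still has values in $C_2$. It equals $-\frac12\Omega_{ab}z^b+O(|z|^2)$, where $\Omega_{ab}=[\nabla_a,\nabla_b](0)$. By \eqref{lich}, the Taylor expansion of $\A_t^2$ after the substitution $z=hy$ has its coefficients in $\rr$. Modulo $h\rr$ it is $L+A^2(0)$, where
\[
L=-\sum_j\Bigl(\frac{\partial}{\partial y^{\bar j}}-\frac12\omega_{\bar jb}y^b\Bigr)\Bigl(\frac{\partial}{\partial y^j}-\frac12\omega_{jb}y^b\Bigr)
\]
and $\omega_{ab}\in\Lambda^2T^*_\C X$ is the class of $h^2\Omega_{ab}$. Hence $\kappa_k\in C_k$. Since $L$ commutes with $A^2(0)$, the class of $\sum h^k\kappa_k$ modulo $h\rr$ is
\[
e^{-L}(0,0)\;e^{-A^2(0)} .
\]
By Step 1, the pointwise supertrace of the kernel has no singular term. Its limit is, up to a constant, the component of top degree along $X$ of $e^{-L}(0,0)\str e^{-A^2}$.

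The form $e^{-L}(0,0)$ is a universal polynomial in the $\omega_{ab}$. These have no component of type $(0,2)$, because $\Omega_{ab}$ does not raise the degree. After multiplying the homogeneous components of $e^{-L}(0,0)$ by constants, we obtain an even element $\Theta$ of $W_0$ at the given point. The limit density determines $\Theta$, as one sees by taking $A=d+\beta$ on the trivial line bundle, with $\beta$ an arbitrary odd form. So $\Theta$ is independent of the chart, and is a smooth form on $X$.

\smallskip
\textit{Step 4: $\Theta$ is closed.} Let $B$ be a point and let $A=d+s\beta$, with $\beta$ an odd form on $X$. The number $\ch(\A_t)$ is independent of $s$. Differentiating its limit at $s=0$, we find $\int_Xd\beta\wedge\Theta=0$ for every $\beta$.
\end{proof}

\subsection{The analytic direct image}
By Proposition \ref{local}, the form $\CS((\A_t)_{\varepsilon\leq t\leq1})$ has an expansion in powers of $\varepsilon^{1/2}$ and $\log\varepsilon$. Let $\xi(A)$ be its constant term. With the index class of Proposition \ref{index}, we put
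\[
q_{\mathrm{an}}(E,A)=\ind(\A_1)-a(\xi(A))\quad\in\hK(B).
\]
This class is additive, natural in $B$, and has curvature $\int_X\ch(A)\Theta$. By \eqref{homotopy},
\[
q_{\mathrm{an}}(E,A_1)-q_{\mathrm{an}}(E,A_0)=a\Bigl(\int_X\CS(A_0,A_1)\Theta\Bigr).
\]
Since $\Theta$ is closed, we get a natural morphism $q_{\mathrm{an}}:\hK(X\times B)\to\hK(B)$ such that
\[
q_{\mathrm{an}}[E,A]=q_{\mathrm{an}}(E,A),\qquad q_{\mathrm{an}}a(\beta)=a\Bigl(\int_X\beta\,\Theta\Bigr).
\]
It is $\hK(B)$-linear. For a bundle with connection on $B$, this follows from Proposition \ref{index} (iv), as $\xi(A)$ is multiplied by the Chern character form. For a class $a(\beta)$, it follows from the curvature formula.

We orient $q$ by $p^*TX$, with a compatible connection on $TX$, and write $q_*$ for the map $q_*^0$ of Proposition \ref{smoothgysin}. If $B$ is complex, it induces the Gysin morphism of $K_D$.

\begin{proposition}\label{kernel}
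There is a class $u\in\hK(X)$, with $R(u)\in W_0$, such that $q_{\mathrm{an}}(x)=q_*(p^*u\cdot x)$ for all $B$ and all $x\in\hK(X\times B)$.
\end{proposition}

\begin{proof}
Taking for $B$ a point, we see that $\int_X\ch(x)\Theta$ is an integer for all $x\in K(X)$. By Poincar\'e duality in $K$-theory, the pairing $\int_X\ch(x)\ch(x')\Td(X)$ is unimodular on $K(X)$ modulo torsion. Hence the class of $\Theta\Td(X)^{-1}$ lies in $\ch K(X)$, and there is $u_1\in\hK(X)$ with $R(u_1)=\Theta\Td(X)^{-1}\in W_0$.

The difference $q_{\mathrm{an}}(x)-q_*(p^*u_1\cdot x)$ is flat, and it vanishes for $x=a(\beta)$. It defines a natural $K(B)$-linear map
\[
\lambda_B:K(X\times B)\longrightarrow K^{-1}(B,\C/\Z).
\]
A finite complex is a homotopy retract of a closed manifold, namely the double of a regular neighborhood. So $\lambda$ extends to a natural $K$-linear transformation on finite complexes, and then to the reduced groups of pointed ones.

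The topological Gysin map of $q$ is the composition of the product by a Thom class, of the pullback by a collapse map, and of the inverse of the product by a Bott class. Each of these commutes with $\lambda$. Therefore
\[
\lambda_B\circ(\mathrm{id}_X\times q)_*=q_*\circ\lambda_{X\times B}\qquad\text{on }K(X\times X\times B).
\]
On flat classes this Gysin map is the map $q_*$ defined above: by \eqref{defgysin}, both are dual to the map $K_1(B)\to K_1(X\times B)$ which sends $\Sigma$ to $X\times\Sigma$.

Let $\delta\in K(X\times X)$ be the topological Gysin image of $1$ by the diagonal, and put $u_2=\lambda_X(\delta)$. For $x\in K(X\times B)$ we have $x=(\mathrm{id}_X\times q)_*(\mathrm{pr}_{12}^*\delta\cdot\mathrm{pr}_{23}^*x)$. Thus
\begin{align*}
\lambda_B(x)&=q_*\lambda_{X\times B}(\mathrm{pr}_{12}^*\delta\cdot\mathrm{pr}_{23}^*x)\\
&=q_*\bigl(\lambda_{X\times B}(\mathrm{pr}_{12}^*\delta)\cdot x\bigr)&&\text{by linearity}\\
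&=q_*(p^*u_2\cdot x)&&\text{by naturality.}
\end{align*}
The class $u=u_1+u_2$ has the required property.
\end{proof}

\subsection{Comparison with the direct image of sheaves}
We now take for $B$ a complex manifold $Y$.

\begin{proposition}\label{comparison}
For all $x\in G(X\times Y)$, we have $\tau(q_!x)=q_*(p^*u\cdot\tau(x))$ in $K_D(Y)$.
\end{proposition}

\begin{proof}
We write $\equiv$ for congruence modulo $a(W_{-1})$ in $\hK(Y)$. Let $x$ be the class of a complex $\ff$, represented by a cohesive module $(E,A'')$, and let $A=A''+\nabla'$. We grade $\hh$ by the total degree. Then
\[
\mathcal A^{0,*}(Y,\hh)=\mathcal A^{0,*}(X\times Y,E),
\]
and $A''$ makes $\hh$ a cohesive module of infinite rank on $Y$. The operator $\A_t-A''$ is the sum of $e^j\nabla'_j$ and of the part of $\nabla'$ along $Y$. It has weight $-1$, so $\A_t$ is adapted. The grading of $\hh$ is bounded, and a trace class operator of nonzero degree has zero supertrace. Hence Lemma \ref{weights} holds for $\hh$, and for its sums with bundles of finite rank, with the same proof. In particular $\xi(A)\in W_{-1}$, so that
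\begin{equation}\label{anind}
q_{\mathrm{an}}[E,A]\equiv\ind(\A_1).
\end{equation}

By Grauert's theorem and Theorem \ref{block}, $Rq_*\ff$ is represented by a cohesive module $E'$ on $Y$. The adjunction morphism $q^*Rq_*\ff\to\ff$ is represented by a closed morphism $\phi:q^*E'\to E$ of degree zero. We may view $\phi$ as a closed morphism $E'\to\hh$ with smooth kernel. At a point $y$ of $Y$, its component of form degree zero is a morphism of complexes
\[
E'_y\longrightarrow\mathcal A^{0,*}(X,E_{|X\times\{y\}}).
\]
By construction this is the base change morphism $Li_y^*Rq_*\ff\to R\Gamma(X,Li^*_{X\times\{y\}}\ff)$. It is a quasi-isomorphism, by the projection formula applied to the Koszul resolution of the point $y$.

Let $v$ be the component of form degree zero of the differential of the cone $E'[1]\oplus\hh$. It is exact in each fiber, and up to smoothing operators it is an elliptic complex with the symbol of $\db$. By Hodge theory $v+v^*$ is invertible. Choose an adapted superconnection on $E'[1]$, let $\B_0$ be its direct sum with $\A_1$, and put $\B_1=\B_0+\phi$. Let $\B_2$ be obtained from $\B_1$ by replacing its component of form degree zero by $v+v^*$. Both $\B_1$ and $\B_2$ are adapted to the cone, and they have the same symbol. Using Proposition \ref{index} at each step, we get
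\begin{align*}
\ind(\A_1)-\tau(E')\equiv\ind(\B_0)&=\ind(\B_1)&&\text{by Lemma \ref{weights} (iii)}\\
&\equiv\ind(\B_2)&&\text{by Lemma \ref{weights} (i)}\\
&=a(\eta(\B_2))\equiv0&&\text{by Lemma \ref{weights} (ii).}
\end{align*}
We conclude by \eqref{anind} and Proposition \ref{kernel}.
\end{proof}

\subsection{Proof of Theorem \ref{main} (ii)}
Let $\Delta:X\to X\times X$ be the diagonal. We apply Proposition \ref{comparison} with $Y=X$ and $x=\Delta_!1$. In $K_D(X)$,
\begin{align*}
1=\tau(q_!\Delta_!1)&=q_*\bigl(p^*u\cdot\tau(\Delta_!1)\bigr)\\
&=q_*(p^*u\cdot\Delta_*1)&&\text{by Theorem \ref{immersion}}\\
&=q_*\Delta_*u=u&&\text{by Proposition \ref{gysin} (i).}
\end{align*}
Since $u$ does not depend on $Y$, Proposition \ref{comparison} now gives $\tau q_!=q_*\tau$ for every projection $q:X\times Y\to Y$. A holomorphic map $X\to Y$ is the composition of the immersion of its graph and of $q$. Theorem \ref{immersion} and Proposition \ref{gysin} (i) complete the proof. \qed

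\section{The integral Grothendieck-Riemann-Roch theorem}\label{sec:int}

We will use the following result.

\begin{theorem}[\cite{Wi}, see also \cite{RW}]\label{wilson}
For every $k\in\Z$, the integral homology of $\Omega^\infty\Sigma^{2k}MU$ is torsion free and concentrated in even degrees.
\end{theorem}

\subsection{The relations for smooth maps}
We fix $d$ and $r$ as in the introduction. A \emph{cycle} on a smooth manifold $B$ is an oriented map $f:M\to B$ of real relative dimension $2d$, together with a class $x\in\hK(M)$ of rank $r$. For a monomial $Q\in\Lambda$, put $\widehat Q=Q(\hat c(x),\hat c(T_f))$. A \emph{smoothing} of the cycle is a family of admissible currents $\theta_Q$, of degree $2(\deg Q-d)-1$, such that $f_*R(\widehat Q)-d\theta_Q$ is smooth. An example is
\begin{equation}\label{smoothing}
\theta_Q=Jf_*R(\widehat Q).
\end{equation}
We extend $Q\mapsto\theta_Q$ linearly and put $\theta=\theta_{\ch\cdot\td}$; this is a finite sum for degree reasons. Let $z$ be a smoothed cycle and let $\Phi\in\mathcal P$ be homogeneous of degree $p$. We define $\Phi(z)\in\hH^{2p}(B)$ by the substitutions
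\[
\gamma_0\mapsto\operatorname{rank}f_*^\theta x,\qquad\gamma_i\mapsto\hat c_i(f_*^\theta x),\qquad k_Q\mapsto f_*^{\theta_Q}\widehat Q .
\]

\begin{proposition}\label{universal}
If $\rho(\Phi)=0$, then $\Phi(z)=0$.
\end{proposition}

\begin{proof}
By the choice of $\theta$, the curvature of $\Phi(z)$ is the value of $\rho(\Phi)$ on the forms $f_*R(\widehat Q)-d\theta_Q$. So it is zero. This settles the case $p=0$, and in general
\[
\Phi(z)\in H^{2p-1}(B,\C/\Z)=\Hom(H_{2p-1}(B,\Z),\C/\Z).
\]
By Proposition \ref{smoothgysin} (v), $\Phi(z)$ commutes with generic pullbacks. In particular $\Phi$ takes the same value on any two generic slices of a smoothed cycle on $B\times S^1$.

It follows that $\Phi(z)$ is independent of the smoothing. Indeed, by \eqref{twochoices}, two smoothings differ by currents $\beta_Q+d\zeta_Q$, with $\beta_Q$ smooth and $\zeta_Q$ admissible. The exact terms have no effect, by Proposition \ref{smoothgysin} (i). If $\psi$ is a smooth function on $S^1$ taking the values $0$ and $1$, the currents $\theta_Q+\psi\beta_Q$ form a smoothing on $B\times S^1$ which joins $(\theta_Q)$ to $(\theta_Q+\beta_Q)$.

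Similarly, the double of a cobordism between two cycles is a cycle on $B\times S^1$, which we smooth by \eqref{smoothing}. So $\Phi(z)$ depends only on the cobordism class of the complex oriented map $f$, endowed with the map $M\to BU$ which classifies $x-r$. By the Pontryagin-Thom construction (see \cite[\S\,1]{Qu}), these cobordism classes are the homotopy classes of maps from $B$ to
\[
\Omega=\Omega^\infty\Sigma^{-2d}(MU\wedge BU_+),
\]
and transverse pullback corresponds to composition. The spectrum $MU\wedge BU_+$ is a wedge of even suspensions of $MU$. By Theorem \ref{wilson} and the K\"unneth formula, $H_{2p-1}(\Omega,\Z)=0$.

Let $c\in H_{2p-1}(B,\Z)$. The classifying map $B\to\Omega$ of $z$ factors through a finite complex $B'$ in which $c$ becomes zero. Replacing $B'$ by a closed manifold which retracts onto it, we may assume that $B'$ is a manifold. Let $z'$ be a smoothed cycle classified by $B'\to\Omega$, and deform $g:B\to B'$ to a generic smooth map. Then $\Phi(z)=g^*\Phi(z')$, which vanishes on $c$.
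\end{proof}

\subsection{Proof of Theorem \ref{relations}}
Assume (a). Since $\rho$ is graded, we may take $\Phi$ homogeneous. Let $f:X\to Y$ be holomorphic and let $x\in G(X)$. Consider the cycle $z$ formed by $f$ and a representative of $\tau(x)$, with the smoothing \eqref{smoothing}. By Lemma \ref{J}, the $\theta_Q$ and $\theta$ lie in $W_{-1}$. Hence $f_*^{\theta_Q}\widehat Q$ represents the Deligne class $f_*Q(c(x),c(T_f))$. The image of the chosen representative by $f_*^\theta$ represents $f_*\tau(x)$, which is $\tau(f_!x)$ by Theorem \ref{main} (ii). So $\Phi(z)$ represents $\Phi(f,x)$, and (b) follows from Proposition \ref{universal}.

Conversely, assume that $\rho(\Phi)\neq0$. The space $MU_{2m}(BU)\otimes\Q$ is dual to the part of degree $m$ of $\Lambda\otimes\Q$. It has a basis of pairs $(Z_\alpha,x_\alpha)$, where $Z_\alpha$ is a product of projective spaces and $x_\alpha\in G(Z_\alpha)$ has rank $r$. Choose such a basis for each $m$ which is the degree of a monomial $Q$ such that $k_Q$ occurs in $\rho(\Phi)$. Put $p_\alpha=\dim Z_\alpha-d$ and, for positive integers $n_\alpha$,
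\[
Y=\prod_\alpha(\PP^{p_\alpha})^{n_\alpha}.
\]
For each factor $\PP^{p_\alpha}$ of $Y$, consider the manifold obtained by replacing this factor by $Z_\alpha$. We endow it with the pullback of $x_\alpha$, and map it to $Y$ by sending $Z_\alpha$ to a point of the factor. Let $(f:X\to Y,x)$ be the disjoint union of these data. In $H^*(Y,\Q)$, the value of $k_Q$ is
\[
\sum_{\dim Z_\alpha=\deg Q}\Bigl(\int_{Z_\alpha}Q\bigl(c(x_\alpha),c(TZ_\alpha)\bigr)\Bigr)y_\alpha ,
\]
where $y_\alpha$ is the sum of the point classes of the $n_\alpha$ factors of index $\alpha$. This is an invertible linear change of variables. By \eqref{grr}, the image of $\Phi(f,x)$ in $H^*(Y,\Q)$ is therefore the value at $(y_\alpha)$ of a nonzero polynomial which does not depend on the $n_\alpha$.

If $p_\alpha=0$, then $y_\alpha=n_\alpha$. The monomials in the other $y_\alpha$ with exponents at most $n_\alpha$ are linearly independent. So $\Phi(f,x)\neq0$ for suitable large $n_\alpha$. \qed

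\subsection{End of the proof of Theorem \ref{main}}
Point (iii) is Theorem \ref{relations} for
\[
\Phi=\frac\mu{p!}\,s_p(\gamma_1,\dots,\gamma_p)-k_{\mu[\ch\cdot\td]_{p+d}} .
\]
The same theorem gives the corresponding formula for the rank, so \eqref{grr} holds in rational Deligne cohomology. By the uniqueness theorem of \cite{Gr} (Theorem 6.3 of the arXiv version), two theories of rational Chern classes coincide if they agree on line bundles and both satisfy the Whitney formula, functoriality and GRR for immersions. Together with Section \ref{sec:tau}, this proves (i). \qed

\begin{remark}\label{optimal}
Suppose that a formula $m\,s_p(f_!x)=f_*Q(c(x),c(T_f))$, with $m\in\Z$ and $Q\in\Lambda$ of degree $p+d$, holds for all $f$ of relative dimension $d$ and all $x$ of rank one. By Theorem \ref{relations}, $Q=m\,p!\,[\ch\cdot\td]_{p+d}$. Setting the $c_i$ equal to zero, we see that $T_{p+d}$ divides $m\,p!$. So $m$ is a multiple of $\mu/p!$, and Theorem \ref{main} (iii) is optimal.
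\end{remark}

\section{Appendix. The index class of a superconnection}

Let $X$ be a smooth manifold and $F$ a $\Z/2$-graded bundle on $X\times B$. Let $\hh$ be the sum of $C^\infty(X,F)$ and of a $\Z/2$-graded bundle of finite rank on $B$. We consider superconnections $\A=D+\nabla+Z$ on $\hh$, where:
\begin{enumerate}
\item[--] $D$ is a family of odd first order differential operators along $X$, whose symbol is a self-adjoint Clifford multiplication for some metrics;
\item[--] $\nabla$ is induced by connections on the two bundles;
\item[--] $Z$ is an odd form on $B$ with values in sums of endomorphisms of $F$ and of operators with smooth kernels.
\end{enumerate}
The operator $e^{-\A^2}$ has a smooth kernel, the form $\ch(\A)$ is closed, and the transgression formula holds. If $\A_{[0]}$ is self-adjoint and invertible, the rescaled heat kernels decay exponentially, so that $\eta(\A)$ is defined. For these facts see \cite[Ch.\ 9]{BGV}, including the appendix of that chapter. The next statement is a version of the analytic index of \cite{BS} and \cite{FL}.

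\begin{proposition}\label{index}
There are classes $\ind(\A)\in\hK(B)$, additive and natural in $B$, with the following properties.
\begin{enumerate}
\item[(i)] $R(\ind(\A))=\ch(\A)$, and $\ind(\A_1)-\ind(\A_0)=a(\CS(\A_0,\A_1))$ if $\A_0$ and $\A_1$ have the same symbol.
\item[(ii)] If $\hh$ has finite rank, then $\ind(\A)=[\hh,\A]$.
\item[(iii)] If $\A_{[0]}$ is self-adjoint and invertible, then $\ind(\A)=a(\eta(\A))$.
\item[(iv)] Tensoring $\A$ with a bundle with connection $(E,\nabla)$ on $B$ multiplies $\ind(\A)$ by $[E,\nabla]$.
\end{enumerate}
\end{proposition}

\begin{proof}
As in \cite{AS}, choose a bundle $V$ of finite rank and a smooth map $k:V\to\hh^-$ such that
\[
\A_{[0]}+k:\hh^+\oplus V\longrightarrow\hh^-
\]
is onto at each point of $B$. Its kernel $N$ is a bundle of finite rank. Let $H=V\oplus N$, with $V$ even and $N$ odd, and choose an even connection $\nabla^H$. Together with the orthogonal projection on $N$, the map above gives an isomorphism $\hh^+\oplus V\to\hh^-\oplus N$. Let $\A'$ be a superconnection on $\hh\oplus H$ whose component of degree zero is the sum of this isomorphism and of its adjoint. We put
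\[
\ind(\A)=a\bigl(\eta(\A')-\CS(\A\oplus\nabla^H,\A')\bigr)-[H,\nabla^H].
\]
Its curvature is $\ch(\A)$, whatever the choices. By \eqref{homotopy}, it is unchanged when $k$, $\nabla^H$, $\A'$ and the metrics are deformed. By \eqref{eta}, it is unchanged when $(V,k)$ is replaced by $(V\oplus V',k\oplus0)$. Finally, if $(V',k')$ is another choice, $k\oplus0$ and $0\oplus k'$ are both joined to $k\oplus k'$ by segments along which surjectivity is preserved. So $\ind(\A)$ is well defined, additive and natural.

The second part of (i) follows from \eqref{homotopy}, and (ii) follows from \eqref{eta}. For (iii) we take $V=0$ and $\A'=\A$. For (iv) we tensor all the choices with $(E,\nabla)$, which multiplies $\eta$ and $\CS$ by $\ch(\nabla)$.
\end{proof}

\end{document}
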